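\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*),leftmargin=1cm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fn}{\mathbf{n}}
\newcommand{\cf}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cat}{Cat}

\title[The relaxation time of the triangulation walk]{Poissonized laminations and the\\ relaxation time of the triangulation walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
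We show that the flip walk on triangulations of a convex $n$-gon has relaxation time of order exactly $n^2$. This settles a problem of David Aldous, who conjectured the order $n^{3/2}$. The bounds in the literature are $n^{3/2}$ from below and $n^2$ times a power of $\log n$ from above. In both halves of the proof we randomize the total mass, so that the pieces of the structure become independent, and we pass to a random lamination of a circle. A rotation of the lamination is a sum of twists of its individual chords. Since each twist runs around a closed loop, the effect of a rotation is bounded by the Dirichlet form, and this leads to the upper bound. For a coefficient of the conformal welding of the lamination, which is holomorphic in every twist, the inequality can be reversed. This gives the lower bound.
\end{abstract}

\maketitle

\section{Introduction}

\noindent A triangulation of a convex $n$-gon is a set of $n-3$ non-crossing diagonals. Removing one of them leaves a quadrilateral, and a \emph{flip} replaces the removed diagonal by the other diagonal of that quadrilateral. The \emph{triangulation walk} flips a uniformly chosen diagonal at each step. In terms of dual trees, it is the rotation walk on planar binary trees. It is reversible with respect to the uniform distribution.

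Aldous \cite{AldousCircle,AldousOP} asked for the order of its relaxation time $t_{\rm rel}(n)$, the inverse of its spectral gap, and conjectured that this is $n^{3/2}$. Molloy, Reed and Steiger \cite{MRS} proved a lower bound of that order and the first polynomial upper bound. The upper bound on the mixing time was reduced to $O(n^5\log n)$ by McShine and Tetali \cite{MT} and to $O(n^3\log^3n)$ by Eppstein and Frishberg \cite{EF}. Recently, Alev, Frishberg, Sarantis and Tetali \cite{AFST} bounded the relaxation and mixing times by $n^2(\log n)^{O(1)}$. The purpose of this paper is to determine $t_{\rm rel}(n)$ up to a constant factor. Our proofs use none of these earlier bounds.

Let $T$ be a uniform triangulation of the $n$-gon, and let $T^e$ be the result of flipping $e\in T$. We write $\nabla_ef=f(T^e)-f(T)$ and
\begin{equation}\label{eq:form}
 \cE(f)=\frac12\,\bE\sum_{e\in T}|\nabla_ef|^2,\qquad
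 t_n=\sup_{f\text{ non-constant}}\frac{\Var f}{\cE(f)},\qquad n\ge4,
\end{equation}
with $t_3=0$. Then $t_{\rm rel}(n)=(n-3)t_n$. Throughout, $c$ and $C$ denote positive constants that do not depend on $n$ and may change from line to line.

\begin{theorem}\label{thm:upper}
 There is a constant $C$ such that $t_n\le Cn$ for all $n\ge4$.
\end{theorem}

\begin{theorem}\label{thm:lower}
 There is a constant $c>0$ such that $t_n\ge cn$ for all $n\ge4$.
\end{theorem}

\begin{corollary}
 The relaxation time of the triangulation walk satisfies $cn^2\le t_{\rm rel}(n)\le Cn^2$.
\end{corollary}

It follows that the total variation mixing time is at least $cn^2$. We do not determine its exact order. The proof of Theorem \ref{thm:upper} uses compactness and gives no explicit constant.

\subsection{The Aldous chain and Poissonized triangulations}

Forman, Pal, Rizzolo and Winkel \cite{FPRW} treat a different Markov chain on binary trees, the Aldous chain, which moves one leaf at a time. They project a tree onto the subtree masses seen from a branch point, and they give up the constraint on the total mass. With a Gamma distributed total mass the subtrees become independent, and their genealogy is recorded by a splitting tree. Exact identities are proved in this Poissonized model and then carried back to unit mass.

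Like them, we randomize the total mass. The diffusions of \cite{FPRW} play no role here; we use Poissonization to compare Dirichlet forms. For Theorem \ref{thm:upper}, we sample the triangulation from a Brownian continuum random tree of Gamma distributed mass, and we cut the tree at Poisson points. The resulting blocks form a splitting tree, and each diagonal is cut independently, with a probability that does not depend on the triangulation. The proof ends with a projection onto the three masses at a branch point. For Theorem \ref{thm:lower}, we place independent exponential masses between the letters of a word that encodes the triangulation.

\subsection{Rotations and twists}

We now describe informally what Poissonization gains. In both models we obtain a random family of non-crossing chords of a circle, whose law is invariant under \emph{twisting} one chord, that is, sliding both of its ends at unit speed around the region left free by the other chords. Twisting all chords at once rotates the circle.

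On a circle of length about $n$, a single twist is a local move that returns to its starting point in a time of order one. Rotation is therefore a superposition of short loops. We deduce that a rotation by $\theta$ changes a function $f$ by $O(\theta\,\cE(f))$ in mean square. The bound is linear in $\theta$, whereas a path argument would make it quadratic. So a function with $\cE(f)\ll1/n$ is almost invariant under macroscopic rotations of the polygon and of its parts, and such a function turns out to be almost constant. Conversely, suppose that $F$ has only non-negative frequencies in every twist. These frequencies cannot cancel, and they add up to the frequency of $F$ under rotation, which can be of order $1/n$. Such an $F$ is a slow mode.

Bounding an antisymmetric form by decomposing it into cycles is the idea behind Varadhan's sector condition \cite{Varadhan}. Our Poisson cuts are those of Aldous and Pitman \cite{AP}, which Th\'evenin \cite{Thevenin} represented as laminations. Our slow mode comes from conformal welding, which has been used to embed planar trees by Biane \cite{Biane}, Bishop \cite{Bishop}, and Lin and Rohde \cite{LR}, among others. Its holomorphic dependence on the twists is a form of the classical fact that critical values are local coordinates for polynomials.

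\section{Laminations: preliminaries and Poisson cuts of the Brownian tree}

\noindent In this section we fix notation and state the known facts that we use.

\subsection{Resampling cells}

A set $D$ of non-crossing diagonals divides the polygon into \emph{cells}. We write $|G|$ for the number of sides of a cell $G$, and $e\subset G$ if the diagonal $e$ is interior to $G$. Given $D\subset T$, the cells are triangulated independently and uniformly. Let $\Var_G$ be the variance under resampling the triangulation of $G$. By the Efron--Stein inequality and \eqref{eq:form}, under the conditional law given $D\subset T$,
\begin{equation}\label{eq:cells}
 \Var f\le\sum_G\bE\Var_Gf,\qquad
 \bE\Var_Gf\le\frac{t_{|G|}}2\,\bE\sum_{e\subset G}|\nabla_ef|^2 .
\end{equation}
An $m$-gon has $\Cat_{m-2}\le4^m$ triangulations, where $\Cat_j\sim4^j/\sqrt{\pi j^3}$ is the Catalan number. The flip graph is connected, so Cauchy--Schwarz along a path gives, for real $f$,
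\begin{equation}\label{eq:crude}
 (\max f-\min f)^2\le16^m\cE(f),\qquad\text{and hence}\quad t_m\le16^m.
\end{equation}

\subsection{Laminations}

Let $\bS_m=\mathbb R/m\mathbb Z$, and let $R_\theta$ denote rotation by $\theta$.

\begin{definition}
 A \emph{chord} is a pair of points of $\bS_m$. A \emph{lamination} $L$ is a countable set of non-crossing chords with distinct endpoints. A \emph{face} $\Phi$ of $L$ is a maximal set of points not separated by any chord, of positive Lebesgue measure $m(\Phi)$. We call $m(\Phi)$ its \emph{perimeter}. Lebesgue measure and the cyclic order identify $\Phi$ with a circle of length $m(\Phi)$, on which each chord bounding $\Phi$ becomes a single point, called a \emph{pinch}. We write $e_{s,a}$ for the chord joining the points $s$ and $s+a$ of this circle. The loop $s\mapsto L+e_{s,a}$ is a \emph{twist}.
\end{definition}

Here $L+e$ and $L-e$ denote $L$ with the chord $e$ added or removed.

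\subsection{Poisson cuts of the Brownian tree}

Let $\fn$ be It\^o's measure on positive Brownian excursions $X$, with duration $|X|$, so that $\fn(|X|\in dm)=c\,m^{-3/2}dm$. An excursion of duration $m$ codes a planar continuum tree. We view its length measure as the measure
$$\ell=\int_0^\infty\sum_{(x,y)}\delta_{\{x,y\}}\,dh$$
on chords of $\bS_m$, where $(x,y)$ runs over the excursion intervals of $X$ above level $h$. If $X$ is a Brownian excursion of duration $m$, we call $\ell$ a \emph{Brownian length measure} on $\bS_m$. Given $\ell$, consider a Poisson process of \emph{cuts} $(\mu,e)$ with intensity $d\mu\,\ell(de)$, $\mu>0$. The chords with $\mu\le\lambda$ form the \emph{Poisson lamination} $L_\lambda$ of rate $\lambda$.

\begin{proposition}[\cite{AldousCRT,RY} and \cite{AP,AS,ADV}]\label{prop:brownian}\
 \begin{enumerate}
  \item The law of $\ell$ is rotation invariant. Its mean measure has density $\kappa_m(y-x)$ on $\{0<x<y<m\}$, where $\kappa_m(a)=c\,(a(m-a)/m)^{-3/2}$. Under $\bP(d\ell)\ell(de)$, given $e$, the restrictions of $\ell$ to the two faces of $e$ are independent Brownian length measures.
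  \item The faces of $L_\lambda$ cover $\bS_m$ up to a null set and carry all of $\ell$. Given $L_\lambda$, the restrictions of $\ell$ to the faces are independent Brownian length measures.
 \end{enumerate}
\end{proposition}

Part (i) is re-rooting invariance together with Bismut's decomposition. Part (ii) is the iterated form of the special Markov property of \cite{AS,ADV}. That property says that, under $\fn$, the component of the root is coded by an excursion whose density with respect to $\fn$ depends only on its duration, and that the subtrees cut from it are grafted by a Poisson measure of intensity $c\lambda\,dt\,\fn(dX)$. Thus the faces form a splitting tree, with perimeters as lifetimes. By (i), (ii) and the Mecke formula, $L=L_\lambda$ satisfies
\begin{equation}\label{eq:mecke}
 \bE\sum_{e\in L}H(L-e,e)=\lambda\,\bE\sum_{\Phi\text{ face of }L}\int_0^{m(\Phi)/2}\kappa_{m(\Phi)}(a)\int_\Phi H(L,e_{s,a})\,ds\,da
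\end{equation}
for measurable $H\ge0$. This is the invariance under twisting.

Now let $m=1$. Let $U_0=0$, and let $U_1,U_2,\ldots$ be i.i.d.\ uniform on $\bS_1$, independent of $\ell$ and the cuts. We call these points \emph{marks}. The planar tree spanned by $U_0,\ldots,U_{n-1}$ is dual to a triangulation $T_n$ of the $n$-gon, whose sides are the marks in cyclic order. Given some of the sides, a \emph{branch triangle} is a triangle dual to a branch point of the subtree that they span. Let $\Gamma_n\sim\texttt{Gamma}(n-\frac32,1)$ be independent of everything else. The \emph{Poissonized tree} is obtained by multiplying masses by $\Gamma_n$ and lengths by $\sqrt{\Gamma_n}$. Its law is that of $\fn$ conditioned to carry $n-1$ points of a unit rate Poisson process.

\begin{proposition}[\cite{AldousCRT,LeGall}]\label{prop:sample}\
 \begin{enumerate}
  \item $T_n$ is uniform and independent of the order in which $U_1,\ldots,U_{n-1}$ appear. Given both, the $2n-3$ edges of the spanned subtree of the Poissonized tree have i.i.d.\ exponential lengths, with a rate $b$ that does not depend on $n$. Given also the lengths, the subtrees grafted on the two sides of the edges form independent Poisson processes of intensity $c\,dh\,e^{-|X|}\fn(dX)$.
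  \item Fix $k$. The positions in $T_n$ of the sides $U_0,\ldots,U_k$ and of the vertices of their branch triangles, divided by $n$, converge a.s.\ to distinct points of $\bS_1$.
 \end{enumerate}
\end{proposition}

Part (ii) holds by the Glivenko--Cantelli theorem, since the marks are leaves and each branch point is coded by three distinct times.

\section{Twisting and the upper bound}

\noindent This section contains the proof of Theorem \ref{thm:upper}. All functions in it are real.

\subsection{Rotation as a sum of twists}

Let $L$ be a Poisson lamination of rate $\lambda$ on $\bS_m$, and fix a finite set $S\subset\bS_m$. Each chord splits $S$ into two parts. Let $h(L)$ be a function of the set of splits induced by $L$ that have at least two points on each side. We call a point of a face $\Phi$ \emph{special} if it belongs to $S$, or if it is a pinch with a point of $S$ behind it. Let $d(\Phi)$ be the number of special points, and put
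$$\omega_h(\Phi,a)=\operatorname*{ess\,sup}_s|h(L+e_{s,a})-h(L)|,\qquad
 Q(h)=\lambda\,\bE\sum_\Phi d(\Phi)^2\int_0^{m(\Phi)/2}\kappa_{m(\Phi)}(a)\,\omega_h(\Phi,a)^2\,da .$$

\begin{lemma}\label{lem:sector}
 For all $\theta\ge0$, we have $\bE\big[(h(R_\theta L)-h(L))^2\big]\le24\,\theta\,Q(h)$.
\end{lemma}

\begin{proof}
 We may assume that $Q(h)<\infty$. Since $h$ takes finitely many values, all integrals below then converge absolutely. Let $v=v_u=h\circ R_{-u}$, where $S+u$ is disjoint from $S$. This is a function of the splits of $S+u$, and $Q(v)=Q(h)$ by rotation invariance.

 For $\xi,r\in\Phi$, let $L^-_{\xi,r}$ and $L^+_{\xi,r}$ be obtained from $L$ by adding a chord from $r$ to a point immediately before, respectively after, $\xi$. If $\xi$ is the pinch of a chord $\{p,q\}$, with $\Phi$ arriving at $p$ and leaving from $q$, these added chords are $\{p,r\}$ and $\{q,r\}$. Define
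 $$I(v)=\lambda\,\bE\sum_\Phi\sum_{\xi\text{ special}}\int_\Phi\kappa_{m(\Phi)}(r-\xi)\,\big(h(L^+_{\xi,r})-h(L^-_{\xi,r})\big)\,v(L^-_{\xi,r})\,dr .$$
 Write $I=I_S+I_{\rm pinch}$, according to whether $\xi$ is a point of $S$ or a pinch.

 \textbf{Step 1}. We group the pairs $(\xi,r)$ by the length $a$ of the shorter arc of $\Phi$ between them. For given $a$, the increments of $h$ are then the jumps of the periodic step function $s\mapsto h(L+e_{s,a})$. They sum to zero, so we may replace $v(L^-_{\xi,r})$ by $v(L^-_{\xi,r})-v(L)$. There are at most $2d(\Phi)$ jumps, each of size at most $2\omega_h$, and $|v(L^-_{\xi,r})-v(L)|\le\omega_v$. By Cauchy--Schwarz,
 $$|I(v)|\le4\,Q(h)^{1/2}Q(v)^{1/2}=4Q(h).$$

 \textbf{Step 2}. Pinches that are not special contribute zero. So $I_{\rm pinch}$ is a sum over all chords $\{p,q\}\in L$ and over their two sides. We apply \eqref{eq:mecke} to this chord. The result is an integral over $L$, a face $\Phi$ of $L$, and cyclically ordered points $p,q,r\in\Phi$. If these points cut $\Phi$ into arcs of lengths $m_1,m_2,m_3$, their density is
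 $$\lambda^2\kappa_{m(\Phi)}(m_1)\,\kappa_{m_2+m_3}(m_2)=c\,\lambda^2\big(m_1m_2m_3/m(\Phi)\big)^{-3/2}.$$
 Hence this measure $\nu$ is invariant under cyclic permutations of $(p,q,r)$. Let $L^p$ be $L$ together with the two sides of the triangle $pqr$ that meet at $p$, and define $L^q,L^r$ likewise. Then
 $$I_{\rm pinch}(v)=\int\big(h(L^q)-h(L^p)\big)\,v(L^p)\,d\nu .$$
 By cyclic symmetry, the integral does not change if we subtract $\frac13(v(L^p)+v(L^q)+v(L^r))$ from $v(L^p)$. Counting jumps as in Step 1 gives $\int(h(L^q)-h(L^p))^2d\nu\le8Q(h)$, and the same holds for $v$. So $|I_{\rm pinch}(v)|\le8Q(h)$ by Cauchy--Schwarz. Together with Step 1, this gives $|I_S(v)|\le12Q(h)$.

 \textbf{Step 3}. Only finitely many chords of $L$ are longer than the smallest spacing of $S$. Thus $u\mapsto h(R_uL)$ is a step function. It jumps only when an endpoint $y$ of a chord satisfies $y+u=x$ for some $x\in S$, and a.s.\ no two such events are simultaneous. We write $h(R_\theta L)-h(L)$ as the sum of these jumps, and we multiply the jump at $u$ by $h(L)=v_u(R_uL)$. We then apply \eqref{eq:mecke} to the chord that causes the jump, substitute $y=x-u$, and use rotation invariance. This yields
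 $$\bE\big[(h(R_\theta L)-h(L))\,h(L)\big]=\int_0^\theta I_S(v_u)\,du .$$
 The left-hand side equals $-\frac12\bE[(h(R_\theta L)-h(L))^2]$, which proves the lemma.
\end{proof}

\subsection{De-Poissonization}

We now transfer Lemma \ref{lem:sector} to triangulations.

\begin{definition}
 Let $f_n$ be functions on triangulations of the $n$-gon, for $n$ in an infinite set. We call this sequence \emph{slow} if $\bE f_n=0$, $\bE f_n^2=1$ and $n\,\cE(f_n)\to0$.
\end{definition}

We regard $f_n=f_n(T_n)$ as a random variable on the common probability space of Proposition \ref{prop:sample}. Fix $\lambda>0$, $\theta\in[0,1]$ and $j\ge1$, and let $\Phi_0$ be the $j$th largest face of $L_\lambda$. Let $\rho$ rotate by $\theta$ the \emph{contents} of $\Phi_0$, that is, the restriction of $\ell$ and the later cuts. The marks and everything else stay in place. By Proposition \ref{prop:brownian}, $\rho$ preserves $\bP$.

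\begin{proposition}\label{prop:invariant}
 If $(f_n)$ is slow, then $f_n\circ\rho-f_n\to0$ in $L^2$.
\end{proposition}

\begin{proof}
 Let $\lambda_*$ be a large constant and $\Lambda=\lambda_*\sqrt{\Gamma_n}$, so that $L_\Lambda$ cuts the Poissonized tree at rate $\lambda_*$. Let $D$ be the set of diagonals of $T_n$ whose dual edges are cut. By Proposition \ref{prop:sample}(i), given $T_n$, the diagonals belong to $D$ independently with probability $p=\lambda_*/(\lambda_*+b)$. In particular, given $D$, the triangulation is uniform among those that contain $D$.

 For $e\in T_n\setminus D$, let $G(e)$ be its cell. At most $C^i$ subtrees of the dual tree with $i$ vertices contain the edge dual to $e$, and each is uncut with probability $(1-p)^{i-1}$. So we can fix $\lambda_*$ such that
 \begin{equation}\label{eq:subcritical}
  \bE\big[\,|G(e)|^3\,16^{|G(e)|}\,\cf\{e\notin D\}\,\big|\,T_n\big]\le C .
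 \end{equation}
 Put $h_n=\bE[f_n\,|\,D]$. By \eqref{eq:cells}, \eqref{eq:crude} and \eqref{eq:subcritical}, $\bE(f_n-h_n)^2\le C\cE(f_n)\to0$. The event $A_n=\{\Lambda\ge\lambda,\ \Gamma_n\le2n\}$ is independent of $f_n$ and $f_n\circ\rho$, and its probability tends to one. It therefore suffices to show that
 \begin{equation}\label{eq:goal}
  \bE\big[(h_n\circ\rho-h_n)^2;A_n\big]\le Cn\,\cE(f_n).
 \end{equation}

 We condition on $\Gamma_n$, the marks, $L_\lambda$, and the contents of the faces other than $\Phi_0$. On $A_n$, the chords of $L_\Lambda$ in $\Phi_0$ form a Poisson lamination of rate $\Lambda-\lambda$. Lemma \ref{lem:sector} applies to $h_n$, with $S$ consisting of the marks $U_0,\ldots,U_{n-1}$ that lie in $\Phi_0$ and the pinches of $\Phi_0$ that hide such marks. So the left-hand side of \eqref{eq:goal} is at most
 \begin{equation}\label{eq:Qbound}
  24\,\bE\bigg[\Lambda\sum_{\Phi\text{ face of }L_\Lambda}d(\Phi)^2\int_0^{m(\Phi)/2}\kappa_{m(\Phi)}(a)\,\omega_{h_n}(\Phi,a)^2\,da\,;\,A_n\bigg].
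 \end{equation}

 A new chord changes $D$ only if it has at least two special points on each side. So only faces with $d(\Phi)\ge4$ contribute. These correspond to cells $G$ of $D$, with $|G|=d(\Phi)$. By \eqref{eq:crude},
 $$\omega_{h_n}(\Phi,a)^2\le16^{|G|}\,\bE\Big[\sum_{e\subset G}|\nabla_ef_n|^2\,\Big|\,D\Big].$$
 Let $\delta_G$ be the smallest gap between special points of $\Phi$, measured in the Poissonized tree. Then $\omega_{h_n}(\Phi,a)=0$ for $a<\delta_G/\Gamma_n$. Also, $\kappa_{m(\Phi)}(a)\le Ca^{-3/2}$ for $a\le m(\Phi)/2$, and on $A_n$,
 $$\Lambda\int_{\delta_G/\Gamma_n}^\infty a^{-3/2}\,da=2\lambda_*\Gamma_n\,\delta_G^{-1/2}\le Cn\,\delta_G^{-1/2}.$$

 It remains to show that $\bE[\delta_G^{-1/2}\,|\,T_n,D]\le C|G|$, since \eqref{eq:subcritical} and \eqref{eq:Qbound} then give \eqref{eq:goal}. Each of the $|G|$ gaps runs along initial segments of two distinct edges that leave the cell. Such a segment ends at the first cut or at the leaf. Given $T_n$ and $D$, the two lengths are independent exponential variables of rate $b+\lambda_*$. Each subtree $X$ grafted along them, on the side of the gap, adds to the gap the mass $|X|_0$ of its root component. These masses form a subordinator with Laplace exponent
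 $$\psi(q)=c\int e^{-|X|}\big(1-e^{-q|X|_0}\big)\,d\fn .$$
 By scaling, $|X|_0\ge|X|/2$ with conditional probability at least $\frac12$ when $|X|$ is small. Hence $\psi(q)\ge c\sqrt q$ for large $q$. The length $Y$ of the gap therefore satisfies $\bE e^{-qY}\le(1+\psi(q)/(b+\lambda_*))^{-2}\le C/(1+q)$, and
 $$\bE\,Y^{-1/2}=\pi^{-1/2}\int_0^\infty q^{-1/2}\,\bE e^{-qY}\,dq\le C.$$
 Summing over the gaps completes the proof.
\end{proof}

\subsection{Ergodicity of face rotations}

\begin{proposition}\label{prop:weak}
 Every slow sequence converges to zero weakly in $L^2(\bP)$.
\end{proposition}

\begin{proof}
 Let $g$ be a weak subsequential limit. It has mean zero and is measurable with respect to $(T_j,j\ge3)$. It is invariant under finite permutations of $U_1,U_2,\ldots$, so by the Hewitt--Savage law it is a function of $\ell$. By Proposition \ref{prop:invariant}, $g\circ\rho=g$ a.s.\ for each of the rotations $\rho$ above.

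 \textbf{Step 1}. Let $\widehat\bP_k=\bP(d\omega)\,\ell(de_1)\cdots\ell(de_k)$. We claim that, $\widehat\bP_k$-a.e., $g$ is unchanged by the map $\rho_0$ that rotates by $\theta$ the contents of a face $\Phi$ of $\{e_1,\ldots,e_k\}$. We may restrict to tuples whose faces all have perimeter at least $\varepsilon$, which makes $\widehat\bP_k$ finite. Iterating Proposition \ref{prop:brownian}(i) shows that $\rho_0$ preserves $\widehat\bP_k$.

 Let $\rho_\lambda$ rotate the contents of the largest face of $L_\lambda+e_1+\cdots+e_k$ inside $\Phi$. By the Mecke formula, adding $e_1,\ldots,e_k$ to $L_\lambda$ amounts to choosing $k$ chords of $L_\lambda$ under $\lambda^{-k}\bP$. So $\rho_\lambda$ preserves both $\widehat\bP_k$ and $g$.

 As $\lambda\downarrow0$, the perimeter of this largest face tends to $m(\Phi)$. Thus $\ell$-a.e.\ chord $e$ in $\Phi$ eventually lies in that face, and $\rho_\lambda e\to\rho_0e$. For each of the $j-3$ diagonals of $T_j\circ\rho_0$, choose a typical chord that induces the corresponding split of the marks. For small $\lambda$ the same splits occur under $\rho_\lambda$, and so $T_j\circ\rho_\lambda=T_j\circ\rho_0$. Now $g$ is a limit in measure of functions of finitely many $T_j$, and all the maps preserve the measure. Hence $g\circ\rho_\lambda\to g\circ\rho_0$ in measure, which proves the claim.

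 \textbf{Step 2}. We call a face with its length measure, taken up to rotation, a \emph{piece}. We claim that $g$ is $\widehat\bP_k$-a.e.\ a symmetric function of the $k+1$ pieces. Label the pieces at random. For an ordering $\pi$ of the labels, let $B_\pi$ be the event that each piece other than the first is adjacent to an earlier one. These events cover all configurations.

 On $B_\pi$, rotate the whole circle uniformly. Then rotate, independently and uniformly, the contents of the two faces of the chord that cuts off the last piece. Continue inside the remaining face with the last piece but one, and so on. By Step 1 this does not change $g$. The law of the result depends only on $\pi$ and the pieces. So on $B_\pi$, $g$ equals a function $g_\pi$ of the pieces. If $\pi'$ differs from $\pi$ by an adjacent transposition, then $B_\pi\cap B_{\pi'}$ contains the event that all other pieces are adjacent to the first piece of $\pi$. This event has positive conditional probability given the pieces, because $(e_1,\ldots,e_k)$ has a positive density. Hence all $g_\pi$ agree.

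 \textbf{Step 3}. Cut each of the $2j-3$ edges of the tree spanned by $U_0,\ldots,U_{j-1}$ at an independent $\texttt{Beta}(\frac12,\frac12)$ fraction of its length. The joint law of $\ell$ and these chords is absolutely continuous with respect to $\widehat\bP_{2j-3}$. So $g$ is a symmetric function of the resulting pieces.

 In the Poissonized tree, the half-edges have i.i.d.\ $\texttt{Gamma}(\frac12,b)$ lengths. By Proposition \ref{prop:sample}(i), given the labeled planar shape, the $j-2$ pieces around the branch points and the $j$ pieces around the marks form two independent i.i.d.\ families, whose laws do not depend on the shape. We recover the original pieces by scaling their total mass to one. Therefore $g$ is independent of the labeled shape, which determines $T_3,\ldots,T_j$. As $j$ is arbitrary, $g$ is independent of itself, and so $g=0$.
\end{proof}

\subsection{Projection onto the central triangle}

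Take the polygon to be regular, and let the \emph{central triangle} $\tau$ of $T$ be the one that contains a fixed generic point very close to the center. This decomposition is also used in \cite{MRS,EF}. The vertices of $\tau$ divide the boundary into three arcs of at most $n/2$ sides each. Let $a(\tau)$ be the length of the shortest arc. The other two have length at least $n/4$.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
 Suppose that $t_n/n$ is unbounded. Then there is a sequence of $n$ along which $t_n/n\to\infty$ and
 \begin{equation}\label{eq:record}
  t_m\le\frac mn\,t_n\qquad\text{for all }m\le n .
 \end{equation}
 Choose $f=f_n$ with mean zero, variance one and $\cE(f)=1/t_n$. This sequence is slow. Put $\varphi(\tau)=\bE[f\,|\,\tau]$. By \eqref{eq:cells} and \eqref{eq:record}, $\bE\Var(f\,|\,\tau)\le\frac12+\frac1n$, and so $\bE[f\varphi]\ge\frac12-\frac1n$. We obtain a contradiction by showing that $\bE[f\varphi]\to0$.

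 \textbf{Step 1}. Let the \emph{skeleton} $Z$ consist of the sides $U_1,\ldots,U_k$ of $T_n$ and their $k-2$ branch triangles. Its \emph{points} are these sides and the vertices of these triangles. For a triangle $\sigma$ of $Z$, let $Z^\sigma$ be $Z$ with $\sigma$ removed, and let $G_\sigma$ be the cell of $Z^\sigma$ that contains $\sigma$. Write $\bar f(z)$ for the average of $f$ over the triangulations that contain the triangles of $z$.

 Given $Z$, the triangulation is uniform among those that contain its triangles. The same is true given $Z^\sigma$, under the measure that sums over $\sigma$, because a triangulation containing $k-3$ of the branch triangles has exactly one more. The cells of $Z$ and the cells $G_\sigma$ have at most $3(s+1)$ sides, where $s$ is the largest spacing between the $k$ marked sides. This spacing is independent of $T_n$. Also, each diagonal is interior to at most two of the $G_\sigma$. By \eqref{eq:cells} and \eqref{eq:record}, there are $\varepsilon_k\to0$ such that, for large $n$,
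 \begin{equation}\label{eq:skeleton}
  \bE\big(f-\bar f(Z)\big)^2+\bE\sum_{\sigma\in Z}\big(\bar f(Z)-\bar f(Z^\sigma)\big)^2\le\frac{9\,\bE(s+1)}n\le\varepsilon_k^2 .
 \end{equation}

 \textbf{Step 2}. We first treat the event $B=\{a(\tau)<\eta n\}$. Let $W$ be the event that no marked side lies on the shortest arc, and that all points of $Z$ are at distance at least $\delta n$ from the vertices of $\tau$. Given $\tau$, the polygons behind its sides are uniformly triangulated. We apply Proposition \ref{prop:sample}(ii) to the two large ones, with the side shared with $\tau$ in the role of $U_0$. This shows that on $B$, for large $n$,
 $$\bP(W^c\,|\,\tau)\le2k\eta+r_k(\delta),\qquad\text{where } r_k(\delta)\to0\text{ as }\delta\downarrow0 .$$

 On $B\cap W$, the triangle $\tau$ lies inside a cell of $Z$. It cuts this cell into a polygon with $a(\tau)+1$ sides and two polygons with at least $\delta n$ sides each. Given $Z$, a prescribed such triangle with $a(\tau)=a$ has probability at most $Ca^{-3/2}(\delta n)^{-3}n^{3/2}$. There are at most $Cna$ central triangles with $a(\tau)=a$. Summing over $a<\eta n$ gives $\bP(B\cap W\,|\,Z)\le C\delta^{-3}\sqrt\eta$. Since $\varphi$ and $\bar f(Z)$ have $L^2$ norm at most one,
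 $$|\bE[f\varphi;B]|\le\varepsilon_k+\big(2k\eta+r_k(\delta)\big)^{1/2}+\big(C\delta^{-3}\sqrt\eta\big)^{1/2}.$$
 Choosing first $k$, then $\delta$ and then $\eta$, we make this as small as we wish.

 \textbf{Step 3}. Fix this $\eta$, and choose $k$ and $\delta$ afresh. Let $\varphi'(\sigma)=\varphi(\sigma)$ if $\sigma$ is central with $a(\sigma)\ge\eta n$, and $\varphi'(\sigma)=0$ otherwise. Let $\chi(Z/n)\in[0,1]$ be a continuous function of the smallest distance between the points of $Z/n$, equal to zero below $\delta$ and to one above $2\delta$. On $B^c$, the conditional probability given $\tau$ that $\tau\notin Z$ is at most $3(1-\eta)^k+o(1)$. By Proposition \ref{prop:sample}(ii), applied to the three polygons behind $\tau$, the conditional probability that $\chi(Z/n)\ne1$ is uniformly small for small $\delta$ and large $n$. Together with \eqref{eq:skeleton}, this shows that for large $k$ and then small $\delta$, the quantity $\bE[f\varphi;B^c]$ is as close as we wish to
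 \begin{equation}\label{eq:main}
  \bE\sum_{\sigma\in Z}\bar f(Z^\sigma)\,\varphi'(\sigma)\,\chi(Z/n)=\bE\Big[f\sum_{\sigma\in Z}\Psi_n(Z^\sigma)\Big].
 \end{equation}
 Here $\Psi_n(z)=\sum_{\sigma'}p_n(z,\sigma')\,\varphi'(\sigma')\,\chi((z\cup\sigma')/n)$, and $p_n(z,\sigma')$ is the probability that $\sigma'$ is the missing branch triangle, in a uniform triangulation containing the triangles of $z$.

 Where $\chi\neq0$, the Catalan asymptotics give $p_n(z,\sigma')=n^{-3}(q(z/n,\sigma'/n)+o(1))$ uniformly, with $q$ continuous. Every triangle has probability at least $cn^{-3}$, so $n^{-3}\sum_{\sigma'}\varphi'(\sigma')^2\le C$. Thus, up to a uniform error $o(1)$, the $\Psi_n$ are bounded and equicontinuous functions of $z/n$. Every subsequence has a further subsequence along which they converge uniformly. By Proposition \ref{prop:sample}(ii), $\sum_\sigma\Psi_n(Z^\sigma)$ then converges in $L^2(\bP)$. Since $f_n\to0$ weakly by Proposition \ref{prop:weak}, the expression \eqref{eq:main} tends to zero. Hence $\bE[f\varphi]\to0$.
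\end{proof}

\section{Conformal welding and the lower bound}

\noindent In this section we construct a test function and prove Theorem \ref{thm:lower}. All laminations are now finite, and functions may be complex. Treating real and imaginary parts separately, we still have $\Var f\le t_n\cE(f)$.

\subsection{The welding coefficient}

Let $L$ be a lamination of $\bS_M$. Take the \emph{outer cylinder} $\bS_M\times(-\infty,0]$, and a cylinder $\bS_{m(\Phi)}\times[0,\infty)$ for each face $\Phi$. Glue them along their boundaries by arc length. This gives a flat surface with local coordinate $\zeta=x+iy$, in which each chord has become a cone point of angle $4\pi$. After adding a point at the end of each cylinder, we obtain a Riemann surface $\Sigma(L)$ that is a sphere. Put $w=e^{2\pi i\zeta/M}$ on the outer cylinder.

\begin{definition}
 Let $z$ be the conformal map from $\Sigma(L)$ onto the Riemann sphere with $z=w+O(1/w)$ as $w\to\infty$. The \emph{welding coefficient} $F(L)$ is defined by $z=w+F(L)/w+O(1/w^2)$. For $e\in L$, we write $\Delta_e(L)=F(L)-F(L-e)$. We denote by $m_e$ the perimeter of the face of $L-e$ that contains $e$, and by $d_e$ its number of pinches.
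\end{definition}

The coefficient is unchanged when the circle is rescaled, and
\begin{equation}\label{eq:charge}
 F(R_\theta L)=e^{4\pi i\theta/M}F(L).
\end{equation}
By the area theorem $|F|\le1$, and by Koebe's theorem $z$ maps $\{y\ge-M\}$ into the disc of radius $r_0=2e^{2\pi}$; see \cite{Ahlfors}.

We use the Ahlfors--Bers theorem in the following form \cite[Chapter 5]{AIM}. For a Beltrami coefficient $\mu$ supported in that disc, with $\|\mu\|_\infty<1$, let $z+b(\mu)/z+\cdots$ be the principal solution. Then $b$ is holomorphic in $\mu$, its derivative at zero is $\mu\mapsto\pi^{-1}\int\mu$, and $|b(\mu)|\le r_0^2\|\mu\|_\infty$. If two of our surfaces are related by a quasiconformal map that is the identity on $\{y<-M\}$, then their coefficients $F$ differ by $b(\mu)$.

\begin{lemma}\label{lem:welding}\
 \begin{enumerate}
  \item If both arcs of the chord $e$ are longer than $M/3$, then $|F(\{e\})|\ge1/9$.
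  \item Divide $[0,M]$ into finitely many arcs, with all endpoints of $L$ among the division points. As a function of the logarithms of the arc lengths, $F$ is Lipschitz for the supremum norm, with an absolute constant.
  \item Fix $L$, a face $\Phi$ of perimeter $m$, and $a\in(0,m)$. There is a bounded, $m$-periodic, holomorphic function $g$ on the upper half-plane with $g(i\infty)=F(L)$ and the following property. Let $s$ be real, and let $\delta>0$ be the smallest distance between endpoints of $L+e_{s,a}$. Then $g$ continues analytically across $s$, and
  $$g(s)=F(L+e_{s,a}),\qquad|g'(s+iy)|\le C\delta^{\beta-1}\quad\text{for all }y\ge0,$$
  where $C,\beta>0$ depend only on $M$ and the number of chords. Moreover, $F$ is jointly differentiable in the twists of all chords, near any lamination.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (i) Let the arcs be $\alpha M$ and $(1-\alpha)M$, and let $z_1,z_2$ be the images of the ends of the two face cylinders. Comparing the poles of $d\zeta$ gives $w=(z-z_1)^\alpha(z-z_2)^{1-\alpha}$. Expanding at infinity, we find $F=\frac12\alpha(1-\alpha)(z_1-z_2)^2$. At the critical point, $1=|w|=\alpha^\alpha(1-\alpha)^{1-\alpha}|z_1-z_2|$. So $|z_1-z_2|\ge1$ and $|F|\ge1/9$.

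 (ii) Suppose that the logarithms change by at most a small $\varepsilon$. By scaling, we may assume that $M$ does not change. Let $\phi$ be the piecewise linear map of $[0,M]$ that takes the old arcs to the new ones. Then $|\phi'-1|\le C\varepsilon$ and $|\phi(x)-x|\le C\varepsilon M$. Use $\phi$ to stretch the face cylinders horizontally. On the outer cylinder use $(x,y)\mapsto(x+(\phi(x)-x)(1+y/M)^+,y)$. This map has $\|\mu\|_\infty\le C\varepsilon$, so $F$ changes by at most $C\varepsilon$.

 (iii) For $\operatorname{Im}u\ge0$, slit the cylinder of $\Phi$ along the upward rays from $u$ and $u+a$. Reglue the slits so that the part above height $\operatorname{Im}u$ becomes two cylinders, of circumferences $a$ and $m-a$. Let $g(u)$ be the coefficient $F$ of this surface. Then $|g|\le1$, and for $u=s$ the surface is $\Sigma(L+e_{s,a})$. As $\operatorname{Im}u\to\infty$, the surgery is confined to a disc in the $z$-plane of $\Sigma(L)$ whose radius $r$ tends to zero. The area theorem gives $|g(u)-F(L)|\le r^2$.

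 Let $u=s+iy$. The ball $B$ of radius $\delta/4$ around the new cone point is a branched double cover of a Euclidean disc. Let $\chi$ be a smooth function supported in $B$, equal to one near the cone point, with $|\nabla\chi|\le C/\delta$. Replacing $d\zeta$ by $d\zeta+v\,d\chi$ moves the cone point by $v$, and so produces the surface with parameter $u+v$. The Beltrami coefficient $v\chi_{\bar\zeta}/(1+v\chi_\zeta)$ is holomorphic in $v$. Hence $g$ is holomorphic near $u$, and
 $$|g'(u)|\le C\delta^{-1}\operatorname{area}z(B).$$
 Moving all cone points at once in this way gives the joint differentiability.

 It remains to show that $\operatorname{diam}z(B)\le C\delta^{\beta/2}$. Let $k$ be the number of cone points, and let $r(\cdot)$ be the flat distance from the new one. A point with $r(\cdot)\le r$ is joined to some cone point by a straight segment of length at most $r$. So these points cover an area of at most $2\pi kr^2$. It follows that $\min\{1,\log^+(r(\cdot)/\delta)/\log(M/\delta)\}$ has Dirichlet integral at most $Ck/\log(M/\delta)$. In the $z$-plane, this function vanishes on the connected set $z(B)$ and equals one outside the disc of radius $r_0$. Any such function has Dirichlet integral at least $c/\log(4r_0/\operatorname{diam}z(B))$, by Gr\"otzsch's inequality \cite{Ahlfors}. Comparing the two bounds proves the claim.
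\end{proof}

\subsection{The twist energy}

Let $\bP_k$ be normalized Lebesgue measure on the $k$-tuples of non-crossing chords of $\bS_M$. Under $\bP_k$, the endpoints are $2k$ independent uniform points, joined by a uniform non-crossing matching. Given all chords but one, and given the face and the arc length of the remaining chord, its position $s$ is uniform.

\begin{proposition}\label{prop:energy}
 For all $k$ and $M$, we have $\displaystyle\bE_k\sum_{e\in L}\frac{|\Delta_e(L)|^2}{m_e}\le\frac2M$.
\end{proposition}

\begin{proof}
 Let $\partial_e$ be the derivative along the twist of $e$. By \eqref{eq:charge},
 \begin{equation}\label{eq:euler}
  \sum_{e\in L}-i\,\overline F\,\partial_eF=\frac{4\pi}M|F|^2 .
 \end{equation}
 Each term is integrable by Lemma \ref{lem:welding}(iii), since $\delta^{\beta-1}$ is. By the same lemma, along one twist we have $g(u)=\sum_{j\ge0}g_je^{2\pi iju/m}$, with $m=m_e$ and $g_0=F(L-e)$. We apply Parseval's identity at height $y$ and let $y\downarrow0$, using dominated convergence. This gives
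 $$\frac1m\int_0^m-i\,\overline{g(s)}\,g'(s)\,ds=\sum_{j\ge1}\frac{2\pi j}m|g_j|^2\ge\frac{2\pi}m\cdot\frac1m\int_0^m|g(s)-g_0|^2\,ds .$$
 Now take expectations in \eqref{eq:euler} and use $|F|\le1$.
\end{proof}

Lemma \ref{lem:welding}(iii) also shows that the average of $F(L+e_{s,a})$ over $s$ is $F(L)$. This has the following consequence. Add $k$ non-crossing chords $e_1,\ldots,e_k$ to a face of $L$, according to normalized Lebesgue measure. Condition on which face each successive chord splits, and on the two perimeters that it creates. Then the positions of the chords are successively uniform, and therefore
\begin{equation}\label{eq:martingale}
 \big(F(L+e_1+\cdots+e_j),\ 0\le j\le k\big)\quad\text{is a martingale.}
\end{equation}

\begin{lemma}\label{lem:martingale}\
 \begin{enumerate}
  \item $\bE_k|F|^2\ge c$ for all large $k$.
  \item For every $L$ and every face $\Phi$ of perimeter $m$,
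  $$\int|F(L+e)-F(L)|^2\,de\le Cm^{-8}\int\sum_{i=1}^5|\Delta_{e_i}(L+e_1+\cdots+e_5)|^2\,de_1\cdots de_5,$$
  where the integrals run over non-crossing chords in $\Phi$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (i) Let $Y$ be the number of chords both of whose arcs are longer than $M/3$. We apply \eqref{eq:martingale} on the event that $e_1$ is such a chord. With Lemma \ref{lem:welding}(i) and exchangeability, this gives $\bE_k[Y|F|^2]\ge\bE_kY/81$.

 Two endpoints whose ranks differ by an odd number between $0.8k$ and $1.2k$ are matched with probability at least $ck^{-3/2}$. Hence $\bE_kY\ge c\sqrt k$. The chords counted by $Y$ lie on a path of the dual tree, which is a uniform planar tree. So $Y$ is at most twice its height, and $\bE_kY^2\le Ck$ by \cite{FO}. Since $|F|\le1$, Cauchy--Schwarz gives the claim.

 (ii) Take $(e_1,\ldots,e_5)$ under normalized Lebesgue measure. The density of $e_1$ is at least $c/m^2$. By \eqref{eq:martingale}, the left-hand side is at most $Cm^2\Var F(L+e_1+\cdots+e_5)$. It suffices to show that the Gibbs sampler that resamples one of the five chords has a spectral gap, because the conditional variance given the other four chords is at most the conditional mean of $|\Delta_{e_i}|^2$.

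 By scaling, take $m=1$. Each update has density at least one on the compatible chords. From any start, one sweep makes all five chords shorter than $\alpha$ with probability at least $c(\alpha)$. A second sweep then reaches, with density at least one, every configuration whose endpoints avoid the five short arcs. For small $\alpha$, these configurations have probability at least $3/4$. So any two copies of the sampler can be coupled in ten steps with probability bounded below. This implies a spectral gap.
\end{proof}

\subsection{Triangulations as laminations}

Let $N=n-3$. Root the dual tree of $T$ at a side of the polygon, and label its $N+1$ internal nodes in symmetric (left-to-right) order. Whenever $j$ is the right child of $i$, join $i$ to $j-1$. If $j=i+1$, color the point $i$ instead. The maximal chains of right children form a non-crossing partition, and this construction is the classical bijection from binary trees to non-crossing partial matchings of $\{1,\ldots,N\}$ in which each unmatched point is colored or not; see \cite{Stanley}.

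Consider a flip. In one of the two trees there is a node $x$ with left child $y$; let $q$ be the right child of $y$, and let $p$ be the node whose right child is $x$, if these exist. The flip exchanges the right edges $(p,x),(y,q)$ for $(p,y),(y,x)$, and it keeps all labels. So a flip removes at most two chords and adds at most two. If it removes two, then they bound a common face: in one direction because $y$ and $x-1$ can be joined after the removal, and in the other because $y-1$ and $y$ are neighbors. Each chord is removed by at most five flips.

We now Poissonize. Let $\mathbf a=(a_0,\ldots,a_N)$ be i.i.d.\ standard exponential variables, independent of $T$, with sum $M$. Place the point $i$ at $a_0+\cdots+a_{i-1}\in\bS_M$. The matching becomes a lamination $L$, and we write $F=F(T,\mathbf a)$. Given $M$, the density of $L$ with respect to Lebesgue measure on sets of $k$ non-crossing chords is
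\begin{equation}\label{eq:density}
 w_k=\frac{2^{N-2k}N!}{(N-2k)!\,M^{2k}\Cat_{N+1}},\qquad\text{so that}\qquad
 \frac{w_{k+1}}{w_k}=\frac{(N-2k)(N-2k-1)}{4M^2}.
\end{equation}
The probability of having $k$ chords is at most $CN^{3/2}2^{-N}\binom N{2k}$. Hence the event
$$A=\{N/2\le M\le2N,\ N/4\le2k\le3N/4\}$$
fails with probability at most $Ce^{-cN}$. On $A$, for large $N$, adding or removing up to five chords changes the density \eqref{eq:density} by a bounded factor.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
 We may assume that $n$ is large.

 \textbf{Step 1}. Given $M$ and $k$, the variable $\bE[F\,|\,\mathbf a,k]$ is a $U$-statistic of order $2k$ of $N$ independent uniform points. By \eqref{eq:charge} it has mean zero. By Hoeffding's variance bound \cite{Hoeffding}, its variance is at most $2k/N$ times that of its kernel, and hence at most $(2k/N)\bE_k|F|^2$. By Lemma \ref{lem:martingale}(i),
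 $$\bE\Var(F\,|\,\mathbf a)\ge\bE\big[(1-2k/N)|F|^2\big]\ge c .$$

 Let $\tilde{\mathbf a}$ be obtained from $\mathbf a$ by resampling each coordinate independently with probability $\varepsilon$. Our test function is
 $$f_{\mathbf a}(T)=\bE\big[F(T,\tilde{\mathbf a})\,\big|\,T,\mathbf a\big].$$
 The Efron--Stein decomposition gives $\bE|F-f_{\mathbf a}|^2\le\varepsilon\sum_i\bE\Var_{a_i}F$. The variable $\log a_i$ has a log-concave density, so it satisfies a Poincar\'e inequality. By Lemma \ref{lem:welding}(ii), the sum is therefore bounded by an absolute constant. We fix $\varepsilon$ so small that
 \begin{equation}\label{eq:variance}
  \bE\Var(f_{\mathbf a}\,|\,\mathbf a)\ge c .
 \end{equation}

 \textbf{Step 2}. The resampling serves to discount faces with many pinches and a small perimeter. Let $\gamma=\varepsilon/4$ and $W_e=1+d_e^3\,\cf\{m_e<\gamma d_e\}$. A face with $d$ pinches contains at least $d$ of the spacings. So, given $T$ and $\mathbf a$, its perimeter under $\tilde{\mathbf a}$ is below $\gamma d$ with probability at most $e^{\gamma d}(1-\varepsilon/2)^d\le e^{-\gamma d}$. Thus $W_e$, computed from $\tilde{\mathbf a}$, has bounded conditional mean. By Cauchy--Schwarz, for any matching and any of its chords $e$,
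 $$\big|\bE[\Delta_e\,|\,T,\mathbf a]\big|^2\le C\,\bE\big[|\Delta_e|^2/W_e\,\big|\,T,\mathbf a\big].$$

 We compare the two matchings related by a flip through their intersection, removing one chord at a time. The two sides contribute equally, by reversibility. Since $(T,\tilde{\mathbf a})$ has the same law as $(T,\mathbf a)$, we obtain
 $$\bE\,\cE(f_{\mathbf a})\le C\,\bE\sum_{e\in L}\frac{|\Delta_e(L)|^2}{W_e(L)}+C\,\bE\sum_{e,e'}\frac{|\Delta_e(L-e')|^2}{W_e(L-e')},$$
 where $e\ne e'$ run over the chords of $L$ that bound a common face. In the second sum we integrate out $e'$ using \eqref{eq:density}. Given $L-e'$ and $e$, it ranges over a set of Lebesgue measure at most $m_e^2$. Hence
 \begin{equation}\label{eq:weighted}
  \bE\,\cE(f_{\mathbf a})\le C\,\bE\bigg[\sum_{e\in L}\frac{1+m_e^2}{W_e}\,|\Delta_e|^2\,;\,A\bigg]+Ce^{-cN}.
 \end{equation}

 \textbf{Step 3}. Let $J=\bE\sum_e|\Delta_e|^2/m_e$. By Proposition \ref{prop:energy}, $J\le\bE[2/M]=2/N$. If $m_e<1$ or $m_e<\gamma d_e$, then $(1+m_e^2)/W_e\le C/m_e$. So such terms contribute at most $CJ$ to \eqref{eq:weighted}.

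 For $r=1,2,4,\ldots$, call a face \emph{$r$-regular} if its perimeter lies in $[r,2r)$ and it has at most $2r/\gamma$ pinches. Let $J_r$ be the expectation on $A$ of the sum of $|\Delta_e|^2$ over those $e$ that lie in an $r$-regular face of $L-e$. The remaining terms of \eqref{eq:weighted} contribute at most $C\sum_rr^2J_r$.

 We use \eqref{eq:density} to remove $e$, apply Lemma \ref{lem:martingale}(ii), and use \eqref{eq:density} again to add the five chords. This gives
 $$J_r\le Cr^{-8}\,\bE\sum_{e\in L}|\Delta_e|^2K_r(e),$$
 where $K_r(e)$ counts the sets of five chords of $L$, including $e$, whose removal merges six faces into one $r$-regular face. Each of these six faces has at most $2r/\gamma+5$ pinches. Choosing the other four chords one after another, we see that $K_r(e)\le Cr^4$. Moreover, $K_r(e)=0$ unless $m_e<2r$. Therefore $J_r\le Cr^{-3}J$, and $\sum_rr^2J_r\le CJ$.

 We conclude that $\bE\,\cE(f_{\mathbf a})\le C/N$. For each $\mathbf a$ we have $\Var(f_{\mathbf a}\,|\,\mathbf a)\le t_n\,\cE(f_{\mathbf a})$. Taking expectations and using \eqref{eq:variance} gives $t_n\ge cN$.
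\end{proof}

\end{document}
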